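\documentclass[oneside,english]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bs}{\mathrm{Bs}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Counting Zeros of Nonsingular Forms by Height}
\author{Claude}
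\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonsingular form of degree $d$ in $n$ variables is expected to have $O(B^{n-d+\epsilon}+B^{\lfloor n/2\rfloor+\epsilon})$ integer zeros of height at most $B$. For large $d$, the circle method gives this only when $n$ is exponential in $d$. We use the minimal model program and a Koszul complex to bound the Fujita invariant of every subvariety of a complete intersection. Combining this with the recent uniform Bombieri--Lang theorem of Alp\"oge et al., we obtain the expected estimate for all $n$ and $d$, uniformly in the coefficients of the form.
\end{abstract}

\maketitle

\section{Overview}

More than sixty years ago, Birch found an asymptotic formula for the number of integer zeros of bounded height of a nonsingular form, provided that the number of variables is very large compared with the degree. With fewer variables, the zeros may collect on subvarieties, and even the correct upper bound has remained unknown.

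Our aim is to find this upper bound. The central point is geometric: no subvariety of a smooth hypersurface is predicted to carry more points than both the hypersurface itself and a linear space of half its dimension.

Section \ref{sec:background} describes the problem and earlier work on it, and Section \ref{sec:tools} collects the results that we quote. In Section \ref{sec:proof} we prove the geometric statement and deduce the counting theorem, in both cases for arbitrary complete intersections. Section \ref{sec:example} treats a family of forms for which the bound is attained, and Section \ref{sec:closing} contains some further comments.

\section{Notation and Background}\label{sec:background}

For $x\in\Z^n$ we put $|x|=\max_j|x_j|$. Throughout, $B\ge1$ and $\epsilon>0$, and $f\ll g$ means that $|f|\le Cg$ for a constant $C$ independent of $B$. Subvarieties are closed and irreducible, and $\dim\emptyset=-1$. A form is \emph{nonsingular} if its partial derivatives have no common zero in $\CC^n\setminus\{0\}$.

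\subsection{Counting Zeros of a Single Form}

\begin{defn}
For a form $F\in\Z[x_1,\dots,x_n]$, or a system $F$ of such forms, let $N(F;B)$ be the number of $x\in\Z^n$ with $|x|\le B$ and $F(x)=0$.
\end{defn}

A form of degree $d$ takes $O(B^d)$ values on about $B^n$ points, which suggests about $B^{n-d}$ zeros. A nonsingular form can also vanish on a linear subspace of $\Q^n$ of dimension $\lfloor n/2\rfloor$. The folklore expectation is that nothing contributes more.

\begin{conjecture}\label{conj:main}
If $F\in\Z[x_1,\dots,x_n]$ is a nonsingular form of degree $d\ge2$, then
\[
N(F;B)\ll B^{n-d+\epsilon}+B^{\lfloor n/2\rfloor+\epsilon}.
\]
\end{conjecture}

The case $d=2$ is classical. Birch's theorem \cite{Birch} gives the conjecture for $n>(d-1)2^d$, and later refinements such as \cite{BrowningPrendiville} still need $n$ to be exponential in $d$.

For arbitrary $n$ and $d$ there is the dimension growth bound $N(F;B)\ll B^{n-2+\epsilon}$ of Browning--Heath-Brown \cite{BHB} and Salberger \cite{Salberger}. Heath-Brown \cite{HB94} (for $d\ge3$) and Marmon \cite{Marmon} (for $d\ge4$) obtained the exponents $n-3+o(1)$ and $n-4+o(1)$ as $n\to\infty$, and Verzobio \cite{Verzobio} has improved on dimension growth for large $d$. For diagonal cubic forms in six variables, Hooley \cite{Hooley} and Heath-Brown \cite{HB98} proved the conjecture under hypotheses on Hasse--Weil $L$-functions that include the Riemann hypothesis.

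\subsection{Counting Points with the Fujita Invariant}

\begin{defn}
Let $Y$ be a subvariety of positive dimension of a complex projective space, let $\widetilde Y\to Y$ be a resolution of singularities, and let $L$ be the pullback of a hyperplane. The \emph{Fujita invariant} of $Y$ is
\[
a(Y)=\min\{t\ge0:\ K_{\widetilde Y}+tL\text{ is pseudo-effective}\}.
\]
\end{defn}

This does not depend on the resolution. A linear space $\PP^r$ has Fujita invariant $r+1$, and a smooth hypersurface of degree $d$ in $\PP^{n-1}$ has Fujita invariant $\max\{n-d,0\}$. Batyrev and Manin \cite{BatyrevManin} conjectured that a suitable dense open subset of $Y$ has $O(B^{a(Y)+\epsilon})$ rational points of height at most $B$.

Very recently, Ben-Porath \cite{BP} showed how the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{UBL} converts bounds for Fujita invariants into bounds for integer points. He applied this to the number of polynomials with a given Galois group. To count \emph{all} the points of a variety in this way, one has to bound the Fujita invariants of all its subvarieties, however singular they may be.

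Few such bounds are available for an arbitrary smooth hypersurface. Lehmann--Tanimoto--Tschinkel \cite{LTT} and Hacon--Jiang \cite{HaconJiang} show that on a smooth uniruled variety the subvarieties with larger Fujita invariant are not Zariski dense, but this does not say how large their invariants are. The closest results that we know concern rational curves. Browning--Vishe \cite{BrowningVishe} and Browning--Sawin \cite{BrowningSawin} exclude families of rational curves of excess dimension when $n$ is exponential in $d$. Beheshti and Riedl \cite{BeheshtiRiedl} do so for lines when $n\ge2d-3$, and for curves of any fixed degree in a range that depends on that degree.

\subsection{Outline of Results}

For hypersurfaces, Theorems \ref{thm:fujita} and \ref{thm:count} read as follows.

\begin{thm*}
Let $F$ be a nonsingular form of degree $d\ge2$ in $n\ge2$ variables, and let $X\subset\PP^{n-1}_{\CC}$ be its zero locus.
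\begin{enumerate}
\item Every subvariety $Y\subseteq X$ of positive dimension satisfies
\[
a(Y)\le\max\{n-d-\codim_XY,\ \lfloor n/2\rfloor\}.
\]
\item If $F$ has integer coefficients, then
\[
N(F;B)\ll B^{n-d+\epsilon}+B^{\lfloor n/2\rfloor+\epsilon},
\]
where the implied constant depends only on $n$, $d$ and $\epsilon$.
\end{enumerate}
\end{thm*}

Part (2) is Conjecture \ref{conj:main}, in a form that is uniform in $F$. In particular $N(F;B)\ll B^{n-d+\epsilon}$ as soon as $n\ge2d-1$. For nonsingular cubic forms in five and six variables the exponents are $2+\epsilon$ and $3+\epsilon$.

Part (1) uses only standard birational geometry. Part (2) also uses the uniform Bombieri--Lang theorem, which we quote from \cite{BP}. According to \cite[Remark 2.17]{BP}, the proof of that theorem is at present available only as a Lean formalization. We have not examined it, and we use the theorem as a black box.

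The argument has three steps.
\begin{enumerate}
\item Use the minimal model program to replace $Y$ by a singular Fano variety $V$ with a rational map to $X$. When $a(Y)$ is large, this map is defined outside a set of large codimension.
\item Express the derivative of the map as a section of a sheaf which has a Koszul resolution. When $a(Y)$ is too large, a vanishing theorem on $V$ shows that this sheaf has no nonzero sections.
\item Cut the set of zeros into slices of general type, and count the slices.
\end{enumerate}
The use of the minimal model program in (1) is standard in the study of Fujita invariants \cite{LTT,HaconJiang}. Step (2) is a relative of the division lemma of de Rham and Saito \cite{Saito}. Step (3), including the auxiliary variables that remove the loss from rounding, is the method of Ben-Porath \cite{BP}. We carry it out in families in order to obtain uniformity.

\section{Minimal Models and Rational Points}\label{sec:tools}

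We use the terminology of \cite{KM} for singularities of pairs, and Weil divisors have integer coefficients. The following four facts concern normal complex varieties.

\begin{enumerate}
\item[(A)] \cite[Corollary 1.3.3]{BCHM} Let $(Y,\Delta)$ be a projective $\Q$-factorial klt pair such that $K_Y+\Delta$ is not pseudo-effective. Then there are a birational contraction $\phi:Y\dashrightarrow Y'$ and a Mori fibre space $g:Y'\to T$. That is, $(Y',\phi_*\Delta)$ is projective, $\Q$-factorial and klt, the morphism $g$ has connected fibres of positive dimension and relative Picard number one, and $-(K_{Y'}+\phi_*\Delta)$ is $g$-ample.

\item[(B)] \cite[Theorem 18.22]{Flips} Let $(V,\sum b_jD_j)$ be log canonical at a point which lies on each of the effective Weil divisors $D_j$, where $b_j\ge0$. If $K_V$ and all the $D_j$ are $\Q$-Cartier, then $\sum b_j\le\dim V$.

\item[(C)] \cite[Corollary 5.25]{KM} If $V$ is klt and $D$ is a $\Q$-Cartier Weil divisor, then $\OO_V(D)$ is a Cohen--Macaulay sheaf.

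\item[(D)] \cite[Theorem 2.70]{KM} If $V$ is projective and klt and $D$ is an ample $\Q$-Cartier Weil divisor, then $H^j(V,\OO_V(-D))=0$ for $j<\dim V$.
\end{enumerate}

A variety of positive dimension is of \emph{general type} if a smooth projective model has big canonical class. Our arithmetic input is the following theorem from \cite{UBL}, in the form given in \cite[Theorem 2.16]{BP}.

\begin{thm*}[Uniform Bombieri--Lang]
For each $D\ge1$ there is a constant $C$ with the following property. Let $M\le D$, and let $V\subseteq\overline{\Q}^{M}$ be cut out by polynomials of degree at most $D$. Then $V\cap\Q^M$ is covered by at most $C$ subvarieties of $V$. Each of them is cut out by polynomials of degree at most $C$, and is either a point or a variety of positive dimension that is not of general type.
\end{thm*}

We also need a lemma of Davidson and Wooley, which we quote from \cite[Lemma 2.18]{BP}. For a closed subset $V$ of a complex projective space, let $Z_\delta(V)$ be the union of the subvarieties of $V$ of positive dimension and degree at most $\delta$ that are not of general type.

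\begin{lem*}[Davidson--Wooley]
If $V$ is irreducible and of general type, then $Z_\delta(V)$ is not Zariski dense in $V$. If $\mathcal V\subseteq\PP^M\times T$ is a projective family over a complex variety $T$, then $\bigcup_{\tau\in T(\CC)}Z_\delta(\mathcal V_\tau)$ is constructible in $\mathcal V$.
\end{lem*}

\section{Proof of the Main Theorems}\label{sec:proof}

Let $F_1,\dots,F_R$ be complex forms in $n$ variables, of positive degrees $d_1,\dots,d_R$, whose zero locus $X\subset\PP^{n-1}$ has dimension $m=n-R-1\ge0$. Let $\Sing X$ be the set of points of $X$ at which the Jacobian matrix has rank less than $R$, and let $s\ge-1$ be an integer with $\dim\Sing X\le s$. We put
\begin{equation}\label{eq:notation}
\iota=n-\sum_{i=1}^Rd_i,\qquad \lambda=\left\lfloor\frac{m+s+1}{2}\right\rfloor+1.
\end{equation}
For one nonsingular form we take $s=-1$, so that $\iota=n-d$ and $\lambda=\lfloor n/2\rfloor$.

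\subsection{Bounding the Fujita Invariant}

We begin by constructing the Fano variety.

\begin{prop}\label{prop:model}
Let $Y\subseteq\PP^{n-1}$ be a subvariety of positive dimension, and let $t$ be a rational number with $0<t<a(Y)$. Then there are a projective klt variety $V$ of some dimension $r$ with $1\le r\le\dim Y$, an ample $\Q$-Cartier Weil divisor $A$ on $V$, and sections $x_1,\dots,x_n$ of $\OO_V(A)$, such that:
\begin{enumerate}
\item the map $(x_1:\dots:x_n)$ sends $V$ birationally onto a subvariety of $Y$;
\item the divisor $-(K_V+tA)$ is ample;
\item the closed set $\Bs$ of points at which no $x_j$ generates $\OO_V(A)$ is empty or has dimension at most $r-t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\widetilde Y\to Y$ be a resolution. Choose an integer $q>t$, and let $D_1,\dots,D_q$ be the pullbacks of $q$ general hyperplanes. By Bertini's theorem their sum has simple normal crossings, so $\Delta=\frac tq\sum D_j$ defines a klt pair. Since $t<a(Y)$, the divisor $K_{\widetilde Y}+\Delta$ is not pseudo-effective. Let $\phi:\widetilde Y\dashrightarrow Y'$ and $g:Y'\to T$ be as in (A), and put $D_j'=\phi_*D_j$.

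The map $\phi^{-1}$ is an open immersion outside a subset of $Y'$ of codimension at least two. Hence the coordinates give sections $x_1,\dots,x_n$ of $\OO_{Y'}(D_1')$ which map $Y'$ birationally onto $Y$, and each $D_j'$ is the divisor of a linear combination of them. In particular $D_1'$ is big. Because $g$ has relative Picard number one, $D_1'$ is $g$-ample.

Let $\Bs'\subset Y'$ be the set at which no $x_j$ generates $\OO_{Y'}(D_1')$. Off the support of $D_j'$ this sheaf is free and is generated by a linear combination of the coordinates, so at each such point one of the coordinates generates it. Thus $\Bs'$ lies in the support of every $D_j'$. Suppose that a component of $\Bs'$ has codimension $w$, and intersect $Y'$ with $\dim Y'-w$ general very ample divisors. We obtain a klt pair of dimension $w$ with a point on all of the restricted divisors $D_j'$. These are $\Q$-Cartier, since $Y'$ is $\Q$-factorial. Fact (B) now gives $w\ge q\cdot t/q=t$.

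Finally, let $V$ be a general fibre of $g$, let $A=D_1'|_V$, and restrict the $x_j$ to $V$. Then $V$ is klt and $K_V+tA\sim_\Q(K_{Y'}+\phi_*\Delta)|_V$, which gives (2). Statements (1) and (3) hold because $V$ is general and $\Bs\subseteq\Bs'\cap V$.
\end{proof}

We need a vanishing statement that survives the removal of a small closed set.

\begin{lem}\label{lem:vanishing}
Let $V$, $A$, $r$ and $t$ be as in Proposition \ref{prop:model}. Let $c\ge0$ be an integer, and let $W\subset V$ be a closed subset, possibly empty, with $\dim W\le r-c-2$. Then
\[
H^j\bigl(V\setminus W,\ \OO_V(K_V+iA)\bigr)=0
\]
for all integers $i\le t$ and $0\le j\le c$.
\end{lem}

\begin{proof}
Write $\mathcal G=\OO_V(K_V+iA)$. The divisor $-(K_V+iA)=-(K_V+tA)+(t-i)A$ is ample, and $\dim W\ge-1$ forces $c<r$. So $H^j(V,\mathcal G)=0$ by (D). By (C), the sheaf $\mathcal G$ has depth at least $c+2$ at every scheme point of $W$. The local cohomology group $H^{j+1}_W(V,\mathcal G)$ therefore vanishes. The lemma follows from the exact sequence
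\[
H^j(V,\mathcal G)\to H^j(V\setminus W,\mathcal G)\to H_W^{j+1}(V,\mathcal G).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:fujita}
With the notation of \eqref{eq:notation}, every subvariety $Y\subseteq X$ of positive dimension satisfies
\[
a(Y)\le\max\{\iota-\codim_XY,\ \lambda\}.
\]
\end{thm}

\begin{proof}
Suppose not, and choose a rational $t<a(Y)$ with $t>\lambda$ and $t>\iota-\codim_XY$. Take $V$, $A$ and $x_1,\dots,x_n$ from Proposition \ref{prop:model}, and let $\pi:V\setminus\Bs\to X$ be the resulting morphism. Put $c=m-r$. Then $c\ge\codim_XY\ge0$, so
\begin{equation}\label{eq:twist}
\iota-c<t.
\end{equation}

\emph{Step 1: the derivative of $\pi$.} On the smooth locus of $V$ the sheaf $\OO_V(A)$ is invertible. Let $J$ be its bundle of first jets there. This is an extension of $\OO(A)$ by $\Omega^1(A)$, so it has rank $r+1$ and determinant $\OO(K_V+(r+1)A)$. The jets of the sections $x_j$ define a map
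\[
\theta:\OO^{\oplus n}\to J,
\]
given in a local trivialization of $\OO(A)$ by $e_j\mapsto(x_j,dx_j)$. Since $\pi$ is birational onto its image, $\theta$ is surjective at the generic point. One of its maximal minors is thus a nonzero section of $\OO(K_V+(r+1)A)$, and this section extends to $V$ by normality. It follows that $-(K_V+(r+1)A)$ is not ample, so $r+1>t>\lambda$. Hence
\begin{equation}\label{eq:r}
r\ge\lambda.
\end{equation}

\emph{Step 2: the bad set is small.} Let $W=\Bs\cup\pi^{-1}(\Sing X)$, a closed subset of $V$. We have $\dim\Bs\le r-\lambda-1$. If $\Bs$ is nonempty this follows from $t>\lambda$ and Proposition \ref{prop:model}(3), and otherwise it follows from \eqref{eq:r}.

Choose $s+1$ linear forms with no common zero on $\Sing X$. Each of them either vanishes identically on $V$ or cuts out an ample $\Q$-Cartier divisor. The intersection of $W$ with all of their zero sets lies in $\Bs$. Therefore
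\[
\dim W\le\dim\Bs+s+1\le r-\lambda+s.
\]
The definition of $\lambda$ gives $2\lambda\ge m+s+2$. With \eqref{eq:r}, this yields $c+2\le m-\lambda+2\le\lambda-s$, and so
\begin{equation}\label{eq:W}
\dim W\le r-c-2.
\end{equation}

\emph{Step 3: a nonzero section.} Put $U=V\setminus W$. On $U$ the sheaf $\OO(A)=\pi^*\OO(1)$ is invertible and the Jacobian matrix $(\partial_jF_i(x))$ has rank $R$. The rows of this matrix give an exact sequence of vector bundles
\begin{equation}\label{eq:E}
0\to \mathcal M\to\OO_U^{\oplus n}\to \mathcal E\to0,\qquad \mathcal M=\bigoplus_{i=1}^R\OO_U((1-d_i)A).
\end{equation}
The bundle $\mathcal E$ has rank $m+1=(r+1)+c$. Since $\sum(d_i-1)=m+1-\iota$, its determinant is $\OO_U((m+1-\iota)A)$.

The map $\theta$ kills $\mathcal M$. Indeed, by Euler's identity and the chain rule, it sends $\sum_j\partial_jF_i(x)e_j$ to $\bigl(d_iF_i(x),\,d(F_i(x))\bigr)$, and $F_i(x)=0$ on $V$. So on the smooth locus of $U$ we get a generically surjective map $\mathcal E\to J$, and hence a nonzero map
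\[
\textstyle\bigwedge^{r+1}\mathcal E\to\OO_U(K_V+(r+1)A).
\]
This extends to all of $U$, because the source is locally free and the target is reflexive. Using $(\bigwedge^{r+1}\mathcal E)^\vee\cong\bigwedge^c\mathcal E\otimes(\det\mathcal E)^{-1}$, we conclude that
\begin{equation}\label{eq:nonzero}
H^0\bigl(U,\ \textstyle\bigwedge^c\mathcal E\otimes\mathcal G\bigr)\ne0,\qquad\text{where }\mathcal G=\OO_U(K_V+(\iota-c)A).
\end{equation}

\emph{Step 4: there is no such section.} The Koszul complex of \eqref{eq:E} is an exact sequence of vector bundles
\[
0\to\mathcal C_c\to\dots\to\mathcal C_1\to\mathcal C_0\to\textstyle\bigwedge^c\mathcal E\to0,\qquad
\mathcal C_j=\Sym^j\mathcal M\otimes\bigwedge^{c-j}\OO_U^{\oplus n}.
\]
It is locally split, so it remains exact after tensoring with $\mathcal G$. Each $\mathcal C_j\otimes\mathcal G$ is a direct sum of sheaves $\OO_U(K_V+iA)$ with $i\le\iota-c$. By \eqref{eq:twist}, \eqref{eq:W} and Lemma \ref{lem:vanishing}, we have $H^j(U,\mathcal C_j\otimes\mathcal G)=0$ for $0\le j\le c$. Splitting the complex into short exact sequences gives $H^0(U,\bigwedge^c\mathcal E\otimes\mathcal G)=0$. This contradicts \eqref{eq:nonzero}.
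\end{proof}

\subsection{Counting the Zeros}

The next lemma is a version of \cite[Proposition 3.6]{BP} over an arbitrary base. It is our only use of the uniform Bombieri--Lang theorem.

\begin{lem}\label{lem:fibres}
Let $\psi:V\to T$ be a dominant morphism of integral affine varieties over $\Q$. Suppose that every component of its geometric generic fibre has positive dimension and is of general type. Then there are a proper closed subset $E\subset V$ and a constant $C$ such that, for each $\tau\in T(\Q)$, the set $\psi^{-1}(\tau)\setminus E$ has at most $C$ rational points.
\end{lem}

\begin{proof}
Embed $V$ as a closed subset of $\A^M\times T$, and let $\mathcal V$ be its closure in $\PP^M\times T$. The fibres of $\psi$ are cut out by polynomials of bounded degree. By the uniform Bombieri--Lang theorem and B\'ezout's inequality, there are $C$ and $\delta$ such that each $\psi^{-1}(\tau)$ has at most $C$ rational points outside $Z_\delta(\mathcal V_\tau)$.

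The set $Z=\bigcup_{\tau\in T(\CC)}Z_\delta(\mathcal V_\tau)$ is constructible by the Davidson--Wooley lemma. If it were dense in a component of $\mathcal V_\CC$, it would contain a nonempty open set. It would then contain a nonempty open subset of $\mathcal V_\tau$ for some $\tau$ that is generic over $\Q$. This contradicts the first assertion of the same lemma, applied to the components of $\mathcal V_\tau$. So $Z$ is nowhere dense. It is stable under $\mathrm{Aut}(\CC)$, so its closure is defined over $\Q$, and we take $E$ to be the intersection of this closure with $V$.
\end{proof}

For integer points it is useful to allow a logarithmic pole at infinity.

\begin{defn}\label{def:small}
Let $k\ge0$ be an integer. A subvariety $Z\subseteq\A^n_\CC$ is \emph{$k$-small} if its closure in $\PP^n$ has a resolution $\widetilde Z$ with the following property. Writing $L$ for the pullback of the hyperplane at infinity, there is a smooth divisor $\Delta$ with $0\le\Delta\le L$ such that $K_{\widetilde Z}+\Delta+kL$ is pseudo-effective. We allow $\Delta=0$, and points are $k$-small.
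\end{defn}

\begin{lem}\label{lem:slices}
Let $Z\subseteq\A^n_\CC$ be $k$-small, let $e>k+2$ be an integer, and put $h=2e-2$. Define
\[
\rho:Z\times\A^h\to\A^{n+h},\qquad\rho(x,u)=(x,u_1^e,\dots,u_h^e).
\]
If $\Lambda\subset\A^{n+h}$ is a general affine subspace of codimension $k+2$, then $\rho^{-1}(\Lambda)$ is nonempty, and all of its components have positive dimension and are of general type.
\end{lem}

\begin{proof}
Take $\widetilde Z$, $L$ and $\Delta$ as in Definition \ref{def:small}, and let $H\subset\PP^h$ be the hyperplane at infinity. Choose a smooth projective $P$ and a birational morphism $\mu:P\to\widetilde Z\times\PP^h$ such that $\rho$ extends to a morphism $P\to\PP^{n+h}$. Let $L_x$, $L_u$ and $L_\rho$ be the pullbacks to $P$ of $L$, of $H$, and of the hyperplane at infinity in $\PP^{n+h}$. Comparing orders of poles shows that
\[
L_\rho=\max\{L_x,\ eL_u\},
\]
coefficient by coefficient. Let $\Theta$ be the reduced divisor with the same support as $L_\rho$.

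The divisor $\Gamma=\Delta\times\PP^h+\widetilde Z\times H$ is reduced and has simple normal crossings. Every discrepancy of the pair $(\widetilde Z\times\PP^h,\Gamma)$ is therefore at least $-1$, and it is nonnegative for a divisor whose centre is not contained in $\Gamma$. Thus
\[
K_P+\Theta\ge\mu^*(K_{\widetilde Z\times\PP^h}+\Gamma).
\]
Since $K_{\PP^h}+H\sim-hH$, it follows that $K_P+\Theta+kL_x+hL_u$ is pseudo-effective.

We claim that $\Theta+hL_u\le\frac{h+1}{e}L_\rho$. Consider a component of $\Theta$, and let $w$ be its coefficient in $L_u$. If $w\ge1$, then $1+hw\le\frac{h+1}{e}\cdot ew$. If $w=0$, we need only $\frac{h+1}{e}\ge1$, which holds. This proves the claim. As $L_x\le L_\rho$, the divisor
\[
K_P+\Bigl(k+2-\frac1e\Bigr)L_\rho
\]
is pseudo-effective. The map $\rho$ is finite, so $L_\rho$ is big, and hence $K_P+(k+2)L_\rho$ is big. Write it as the sum of an ample $\Q$-divisor and an effective $\Q$-divisor $G$.

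Let $P_\Lambda\subset P$ be the inverse image of the closure of $\Lambda$. By Bertini's theorem it is smooth and nonempty, of pure dimension $\dim Z+h-k-2>0$. None of its components lies in the support of $G$, and they correspond birationally to the components of $\rho^{-1}(\Lambda)$. By adjunction, the canonical class of each component is the restriction of $K_P+(k+2)L_\rho$, and so it is big.
\end{proof}

\begin{prop}\label{prop:count}
Let $S$ be a variety over $\Q$, and let $\mathcal X\subseteq S\times\A^n$ be closed. Suppose that, for each $\sigma\in S(\CC)$, every subvariety of the fibre $\mathcal X_\sigma$ is $k$-small. Then
\[
\#\{x\in\mathcal X_\sigma\cap\Z^n:\ |x|\le B\}\ll B^{k+\epsilon},
\]
uniformly in $\sigma\in S(\Q)$.
\end{prop}

\begin{proof}
Fix an integer $e>k+2$ with $2/e<\epsilon$, and put $h=2e-2$. The hypothesis passes to closed subsets of $\mathcal X$, so by Noetherian induction we may assume the result for all proper closed subsets. We may then suppose that $\mathcal X$ is integral. Replacing $S$ by a dense affine open subset of the closure of the image of $\mathcal X$, we may also suppose that $S$ is integral and affine and that $\mathcal X\to S$ is dominant. The part of $\mathcal X$ discarded here is covered by the induction hypothesis.

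Let $\sigma_0\in S(\CC)$ be generic over $\Q$, and apply Lemma \ref{lem:slices} to each component of $\mathcal X_{\sigma_0}$. Write $\Lambda=\ell^{-1}(y)$, where $\ell:\A^{n+h}\to\A^{k+2}$ is linear. The conclusion of the lemma holds for all these components when $(\ell,y)$ lies in a certain dense open set. Integer matrices are Zariski dense, so this set contains a pair in which $\ell$ has integer coefficients and $y$ is generic over $\Q(\sigma_0)$. For this $\ell$, the morphism
\[
\psi:\mathcal X\times\A^h\to S\times\A^{k+2},\qquad
(\sigma,x,u)\mapsto\bigl(\sigma,\ \ell(x,u_1^e,\dots,u_h^e)\bigr)
\]
satisfies the hypotheses of Lemma \ref{lem:fibres}. Let $E$ and $C$ be as in that lemma.

The set $\mathcal X'$ of points $z\in\mathcal X$ with $\{z\}\times\A^h\subseteq E$ is closed and proper, so its contribution is bounded by induction. Fix $\sigma\in S(\Q)$, and let $N'$ be the number of $x\in\Z^n$ with $|x|\le B$ and $(\sigma,x)\in\mathcal X\setminus\mathcal X'$. For each such $x$, the points $u$ with $(\sigma,x,u)\in E$ lie on a hypersurface whose degree is bounded in terms of $E$. Once $B$ exceeds a constant depending only on $E$ and $e$, there are therefore at least $\frac12B^{h/e}$ points $u\in\Z^h$ with $|u|\le B^{1/e}$ and $(\sigma,x,u)\notin E$.

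On all these triples, $\ell(x,u_1^e,\dots,u_h^e)$ is an integer vector of size $O(B)$. So $\psi$ takes $O(B^{k+2})$ values, each at most $C$ times. Hence
\[
N'\ll B^{k+2-h/e}=B^{k+2/e}.
\]
For smaller $B$ the trivial bound $(2B+1)^n$ suffices.
\end{proof}

The counting theorem now follows.

\begin{thm}\label{thm:count}
Let $F=(F_1,\dots,F_R)$ be a system of forms as at the beginning of this section, with integer coefficients. Then
\[
N(F;B)\ll B^{\iota+\epsilon}+B^{\lambda+\epsilon},
\]
where the implied constant depends only on $n$, $d_1,\dots,d_R$ and $\epsilon$.
\end{thm}

\begin{proof}
We may assume that $s\le m$. Put $k=\max\{\iota,\lambda\}\ge1$. The systems of the given degrees with $\dim X=m$ and $\dim\Sing X\le s$ form an open subset $S$ of an affine space over $\Q$. Let $\mathcal X\subset S\times\A^n$ be their universal zero locus. By Proposition \ref{prop:count}, it is enough to show that every subvariety $Z$ of the affine cone over any such $X$ is $k$-small.

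We may assume that $\dim Z>0$. Let $Y\subseteq X$ be the closure of the image of $Z\setminus\{0\}$, let $\widetilde Y$ be a resolution, and let $L_Y$ be its hyperplane class. The divisor $K_{\widetilde Y}+kL_Y$ is pseudo-effective. This is Theorem \ref{thm:fujita} if $\dim Y>0$, and it is trivial if $Y$ is a point.

Suppose first that $\dim Z=\dim Y$. Choose $\widetilde Z$ so that it has a generically finite morphism $p$ to $\widetilde Y$. Both $K_{\widetilde Z}-p^*K_{\widetilde Y}$ and $L-p^*L_Y$ are linearly equivalent to effective divisors, the second because $p$ is induced by a linear projection. So $K_{\widetilde Z}+kL$ is pseudo-effective, and we take $\Delta=0$.

Otherwise $Z$ is the cone over $Y$. Its projective closure is resolved by a $\PP^1$-bundle $p:\widetilde Z\to\widetilde Y$ with two disjoint sections: $\Sigma$ over the vertex, and $\Delta=L$ at infinity. We have $\Delta\sim\Sigma+p^*L_Y$ and $K_{\widetilde Z}\sim p^*K_{\widetilde Y}-\Sigma-\Delta$. Therefore
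\[
K_{\widetilde Z}+\Delta+kL\sim p^*(K_{\widetilde Y}+kL_Y)+(k-1)\Sigma,
\]
which is pseudo-effective.
\end{proof}

The same argument bounds the number of representations of a nonzero integer.

\begin{cor}\label{cor:affine}
Let $F\in\Z[x_1,\dots,x_n]$ be a nonsingular form of degree $d\ge2$, where $n\ge2$, and let $b$ be a nonzero integer. Then
\[
\#\{x\in\Z^n:\ |x|\le B,\ F(x)=b\}\ll B^{n-d+\epsilon}+B^{\lceil n/2\rceil+\epsilon},
\]
where the implied constant depends only on $n$, $d$ and $\epsilon$.
\end{cor}

\begin{proof}
Put $k=\max\{n-d,\lceil n/2\rceil\}$. The closure of $\{F=b\}$ is the smooth hypersurface $X=\{F=bx_0^d\}\subset\PP^n$, and its section at infinity $\Delta=L$ is smooth. Since $K_X+\Delta+kL\sim(d-n+k)L$, the affine hypersurface is $k$-small. By Theorem \ref{thm:fujita}, every proper subvariety of $X$ of positive dimension has Fujita invariant at most $k$, so the proper subvarieties of $\{F=b\}$ are $k$-small with $\Delta=0$. Now apply Proposition \ref{prop:count} to the family of all pairs $(F,b)$.
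\end{proof}

\section{An Extremal Example: The Forms $G(x)-G(y)$}\label{sec:example}

The following family shows that both terms in Conjecture \ref{conj:main} are needed.

\begin{cor}
Let $G$ be a nonsingular integral form of degree $d\ge2$ in $v$ variables, and let $F(x,y)=G(x)-G(y)$. Then
\[
B^{2v-d}+B^{v}\ll N(F;B)\ll B^{2v-d+\epsilon}+B^{v+\epsilon}.
\]
Moreover, $G$ represents $\gg T^{\min\{1,\,v/d\}-\epsilon}$ integers in $[-T,T]$. The constants in the lower bounds depend on $G$.
\end{cor}

\begin{proof}
The form $F$ is nonsingular in $2v$ variables, so the upper bound is Theorem \ref{thm:count}. The zeros with $x=y$ give $N(F;B)\gg B^v$. Let $\nu(B)$ be the number of values of $G$ at integer points with $|x|\le B$. By the Cauchy--Schwarz inequality,
\[
\nu(B)\,N(F;B)\gg B^{2v}.
\]
As $\nu(B)\ll B^d$, this gives $N(F;B)\gg B^{2v-d}$. Combined instead with the upper bound, it gives $\nu(B)\gg B^{\min\{d,v\}-\epsilon}$. The last assertion follows on taking $B$ to be a small multiple of $T^{1/d}$.
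\end{proof}

For example, every nonsingular ternary cubic form represents $\gg T^{1-\epsilon}$ integers in $[-T,T]$.

The corollary shows that the exponent $\max\{n-d,\lfloor n/2\rfloor\}$ is best possible for every even $n$ and every $d$. For odd $n$, the nonsingular form $G(x)-G(y)+z^d$ shows that the term $B^{\lfloor n/2\rfloor}$ cannot be lowered.

\section{Closing Remarks}\label{sec:closing}

Theorem \ref{thm:count} leaves three natural questions open.
\begin{enumerate}
\item The method gives no lower bounds, and it says nothing about the Hasse principle. In particular it does not extend the range of Birch's asymptotic formula.
\item The factor $B^\epsilon$ comes from the need for the slices to be of general type. It cannot always be dropped, since $x_1x_2-x_3x_4$ has $\gg B^2\log B$ zeros, but one expects to be able to drop it when $n>2d$.
\item We have made no attempt to compute the implied constants, which depend on those in the uniform Bombieri--Lang theorem.
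\end{enumerate}

Finally, Theorem \ref{thm:fujita} bears on rational curves, through the relation between Fujita invariants and deformation spaces used in \cite{LT}. Let $X\subset\PP^{n-1}$ be a smooth hypersurface of degree $d$. Consider a component of the space of maps $\PP^1\to X$ of degree $e\ge1$, and let $Y$ be the subvariety that it sweeps out. A general member lifts to a free curve $C$ on a resolution $\widetilde Y$, so the component has dimension at most
\[
-K_{\widetilde Y}\cdot C+\dim Y\le a(Y)e+\dim Y.
\]
If $n\ge2d-1$, this is at most the expected dimension $(n-d)e+n-2$, which is also a lower bound. So in this range every component has the expected dimension, for every $e$. This consequence does not use the uniform Bombieri--Lang theorem.

\begin{thebibliography}{99}

\bibitem{UBL}
Alp\"oge et al., \emph{Uniform Bombieri--Lang}, Lean formalization (2026). Quoted from \cite[Theorem 2.16]{BP}.

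\bibitem{BatyrevManin}
V.~V. Batyrev and Yu.~I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990), 27--43.

\bibitem{BeheshtiRiedl}
R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021), 2263--2288.

\bibitem{BP}
O.~Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628 (2026).

\bibitem{Birch}
B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BHB}
T.~D. Browning and D.~R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces, II}, Proc. London Math. Soc. \textbf{93} (2006), 273--303.

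\bibitem{BrowningPrendiville}
T.~D. Browning and S.~Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. reine angew. Math. \textbf{731} (2017), 203--234.

\bibitem{BrowningSawin}
T.~D. Browning and W.~Sawin, \emph{Free rational curves on low degree hypersurfaces and the circle method}, Algebra Number Theory \textbf{17} (2023), 719--748.

\bibitem{BrowningVishe}
T.~D. Browning and P.~Vishe, \emph{Rational curves on smooth hypersurfaces of low degree}, Algebra Number Theory \textbf{11} (2017), 1657--1675.

\bibitem{HaconJiang}
C.~D. Hacon and C.~Jiang, \emph{On Fujita invariants of subvarieties of a uniruled variety}, Algebr. Geom. \textbf{4} (2017), 304--310.

\bibitem{HB94}
D.~R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 13--29.

\bibitem{HB98}
D.~R. Heath-Brown, \emph{The circle method and diagonal cubic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{356} (1998), 673--699.

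\bibitem{Hooley}
C.~Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, in Sieve methods, exponential sums, and their applications in number theory, Cambridge Univ. Press (1997), 175--185.

\bibitem{Flips}
J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, Cambridge Univ. Press (1998).

\bibitem{LT}
B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. \textbf{155} (2019), 833--862.

\bibitem{LTT}
B.~Lehmann, S.~Tanimoto, and Yu.~Tschinkel, \emph{Balanced line bundles on Fano varieties}, J. reine angew. Math. \textbf{743} (2018), 91--131.

\bibitem{Marmon}
O.~Marmon, \emph{The density of integral points on hypersurfaces of degree at least four}, Acta Arith. \textbf{141} (2010), 211--240.

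\bibitem{Saito}
K.~Saito, \emph{On a generalization of de Rham lemma}, Ann. Inst. Fourier \textbf{26} (1976), 165--170.

\bibitem{Salberger}
P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. \textbf{126} (2023), 1092--1133.

\bibitem{Verzobio}
M.~Verzobio, \emph{Counting rational points on smooth hypersurfaces with high degree}, arXiv:2503.19451 (2025).

\end{thebibliography}

\end{document}
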